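\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\bO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cJ}{\mathcal J}
\newcommand{\bPi}{\boldsymbol\Pi}
\newcommand{\sS}{\mathsf S}
\newcommand{\sH}{\mathsf H}
\newcommand{\sD}{\mathsf D}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
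\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\He}{He}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\allowdisplaybreaks
\numberwithin{equation}{section}

\title{Hole probabilities in higher Landau levels\\ and quadrature domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the determinantal point process of $q$ consecutive filled Landau levels, a family that contains the pure and the full polyanalytic Ginibre processes. For every smooth Jordan domain $U$, we determine up to a bounded factor the probability that $\sqrt n\,U$ contains no point. Besides explicit terms of orders $n^2$, $n\log n$, $n$, $\sqrt n$ and $\log n$, its logarithm contains a Szeg\H{o}--Widom term, which is unbounded as soon as $q\ge2$. That term is then of order $\log n$ exactly when $U$ is a quadrature domain, and it is of order $(\log n)^2$ for an ellipse.
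\end{abstract}

\section{Introduction and statement of results}\label{sec:intro}

Free electrons that fill some Landau levels of a constant magnetic field form a determinantal point process in the plane. The lowest level gives the infinite Ginibre process. The first $q$ levels give the integer quantum Hall state of filling factor $q$.

Large holes in the Ginibre process have been studied for more than thirty years, by means of rotation invariance or of the Coulomb gas form of the joint density. Neither tool is available for a noncircular hole in higher levels, and to our knowledge even the leading term of the hole probability was unknown there. We find all unbounded terms of its logarithm, for every smooth Jordan domain and every block of consecutive levels. When at least two levels are filled, the expansion has the form known from the Ginibre disk if and only if the Riemann map of the hole is a rational function.

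\subsection{Background and related work}

\paragraph{Hole probabilities in the lowest level.}
For a disk, Forrester \cite{F92} found the first four terms. Charlier \cite{C24} obtained the logarithmic and constant terms, and Noda \cite{N26} treated general radial potentials. We use this disk expansion as an initial condition, see Theorem~\ref{thm:disk}. For holes of general shape, the leading term is due to Adhikari and Reddy \cite{AR17}, with extensions to other Coulomb gases in \cite{A18,C23}. For nonradial determinantal Coulomb gases without a hole constraint, a free energy expansion was recently derived from the one-point density in \cite{FE26}.

\paragraph{Higher Landau levels.}
The processes considered here were studied by Shirai \cite{S15} and by Haimi and Hedenmalm \cite{HH13}. A single level is a Weyl--Heisenberg ensemble with a Hermite window \cite{APRT17}. The closest work on rare events is that of Fenzl and Lambert \cite{FL22}, who proved precise and large deviation estimates for the number of points of one level in a disk. Disk counting statistics for several levels were analysed by Smith, Le~Doussal, Majumdar and Schehr \cite{SLMS22}. For general smooth domains, Leschke, Sobolev and Spitzer \cite{LSS21} obtained two-term asymptotics for traces of functions of the localized Landau projection. A hole probability corresponds to the unbounded function $\log(1-x)$. It is governed by eigenvalues exponentially close to $1$, which such trace formulas do not resolve.

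\paragraph{Block Toeplitz determinants and quadrature domains.}
The new term in our expansion has the form of the constant in Widom's limit theorem \cite{W76}, for a matrix symbol that degenerates as the hole grows. Quadrature domains also occur, by a different mechanism, in the hole problem for the Gaussian entire function, where Nishry and Wennman \cite{NW24} showed that they arise as forbidden regions.

\subsection{The model and the hole}

Fix integers $m\ge0$ and $q\ge1$, and let $L_j$ be the Laguerre polynomials. The kernel
\[
\sum_{j=m}^{m+q-1}L_j(|z-z'|^2)\,e^{z\overline{z'}-|z|^2/2-|z'|^2/2}
\]
projects $L^2(\C,dx\,dy/\pi)$ onto the Landau levels $m,\dots,m+q-1$. Let $\cP_{m,q}(\Omega)$ be the probability that the associated determinantal process has no point in $\Omega$. The pure polyanalytic processes have $q=1$, the full ones have $m=0$, and the Ginibre process has $(m,q)=(0,1)$.

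\begin{assumption}\label{ass}
The hole $U$ is the interior of a $C^\infty$ Jordan curve $\Gamma$.
\end{assumption}

We write $|U|$ for the area, $|\Gamma|$ for the perimeter, $s$ for counterclockwise arclength, $\kappa$ for the curvature, and $N\in\C$ for the outward unit normal. Thus $N'=i\kappa N$. Define $w$ and $\nu$ by
\begin{equation}\label{eq:w}
\partial\bar\partial w=1\ \text{ in }U,\qquad w=0\ \text{ on }\Gamma,\qquad \nu:=\tfrac12\partial_Nw>0 .
\end{equation}
Then $\nu\,ds/2\pi$ is the balayage of $dx\,dy/\pi$ from $U$ to $\Gamma$, and $\int_\Gamma\nu\,ds=2|U|$.

Let $\psi:\D\to U$ be a Riemann map. The domain $U$ is a \emph{quadrature domain of order $d$} if $\psi$ is rational of degree $d$. By \cite{AS76}, rationality of $\psi$ is equivalent to the usual definition: area integration of holomorphic functions is a finite linear combination of point values of the function and its derivatives.

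\subsection{The Szeg\H{o}--Widom term}

Let $\Pi$ be the Szeg\H{o} projection of $L^2(\Gamma,ds)$ onto the Hardy space of $U$. Put $\Pi^\perp=1-\Pi$ and $T(\sigma)=\Pi\sigma\Pi$, the latter acting on the range of $\Pi$. For $z\in\Gamma$, define a positive definite $q\times q$ matrix by
\begin{equation}\label{eq:sigma}
(\sigma_n(z))_{ij}:=\nu^{2m-1}\int_0^\infty\overline{p_i(y)}\,p_j(y)\,e^{-y}\,dy,
\qquad p_j(y):=(1-\partial_y)^m\Bigl(\bar z+\frac{y\bar N}{n\nu}\Bigr)^j ,
\end{equation}
where $0\le i,j<q$. Set
\begin{equation}\label{eq:W}
\cW_n:=\log\det\bigl(T(\sigma_n)T(\sigma_n^{-1})\bigr).
\end{equation}
The unitary map $f\mapsto(f\circ\psi)\sqrt{\psi'}$ identifies $e^{\cW_n}$ with the Szeg\H{o}--Widom constant of the symbol $\sigma_n\circ\psi$ on the unit circle. It does not change if $\sigma_n$ is replaced by $C^*\sigma_nC$ with a constant invertible matrix $C$.

\subsection{Main results}

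The coefficients $C_1,\dots,C_5$ depend on $m$, $q$ and $U$ and are listed in Section~\ref{sec:coeff}. The constants in the remainders may depend on the same data.

\begin{theorem}[Hole probability]\label{thm:main}
Under Assumption~\ref{ass}, as the integer $n$ tends to infinity,
\begin{equation}\label{eq:main}
\log\cP_{m,q}(\sqrt n\,U)=C_1n^2+C_2n\log n+C_3n+C_4\sqrt n+C_5\log n+\cW_n+\bO(1),
\end{equation}
where the coefficients are given in \eqref{eq:C12}--\eqref{eq:C45}.
\end{theorem}

\begin{theorem}[Growth of the Szeg\H{o}--Widom term]\label{thm:W}
If $q=1$, then $\cW_n$ does not depend on $n$. Let $q\ge2$.
\begin{enumerate}
\item[\rm(i)] For every $\varepsilon>0$, $0\le\cW_n=\bO(n^\varepsilon)$.
\item[\rm(ii)] If $U$ is a quadrature domain of order $d$, then $\cW_n=\frac13d(q^3-q)\log n+\bO(1)$.
\item[\rm(iii)] If $U$ is not a quadrature domain, then $\cW_n/\log n\to\infty$.
\item[\rm(iv)] If $U$ is an ellipse with semi-axes $\alpha>\beta>0$, then
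\[
\cW_n=\frac{q^3-q}{6}\,\frac{(\log n)^2}{\log\frac{\alpha+\beta}{\alpha-\beta}}+\bO(\log n).
\]
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
The function $\log\cP_{m,q}(\sqrt n\,U)$ is a linear combination of $n^2$, $n\log n$, $n$, $\sqrt n$ and $\log n$, up to a bounded error, if and only if $q=1$ or $U$ is a quadrature domain.
\end{corollary}

\begin{proof}
Sufficiency follows from \eqref{eq:main} and Theorem~\ref{thm:W}. In the remaining cases, parts (i) and (iii) give $\cW_n=o(\sqrt n)$ and $\cW_n/\log n\to\infty$.
\end{proof}

\begin{remark}
For one level, the coefficient of $\log n$ is the same for all smooth Jordan domains. For $q\ge2$ this fails arbitrarily close to a disk, because $\psi(\zeta)=\zeta+\epsilon\zeta^d$ gives a quadrature domain of order $d$ for every small $\epsilon\neq0$. The source of the effect is the Hankel operator $\Pi^\perp\bar z\,\Pi$, which measures how far a bianalytic function $f_0+\bar zf_1$ must stay from zero on $\Gamma$. We do not determine the bounded remainder in \eqref{eq:main}.
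\end{remark}

Table~\ref{tab} collects the unbounded terms of order smaller than $\sqrt n$.

\begin{table}[ht]
\centering
\caption{The term $C_5\log n+\cW_n$ in \eqref{eq:main}.}\label{tab}
\renewcommand{\arraystretch}{1.45}
\begin{tabular}{lll}
\toprule
Levels & Hole & $C_5\log n+\cW_n$\\
\midrule
$q=1$ & any & $\bigl(\frac13+\frac{m(m-1)}2\bigr)\log n+\bO(1)$\\
$q\ge2$ & disk & $\bigl(\frac{3q^3-q}6+\frac{mq(m-q)}2\bigr)\log n+\bO(1)$\\
$q\ge2$ & quadrature domain of order $d$ & $\bigl(C_5+\frac{d(q^3-q)}3\bigr)\log n+\bO(1)$\\
$q\ge2$ & noncircular ellipse & of exact order $(\log n)^2$\\
$q\ge2$ & not a quadrature domain & $\gg\log n$ and $\bO(n^\varepsilon)$\\
\bottomrule
\end{tabular}
\end{table}

\subsection*{Organization of the paper}

The coefficients and the known disk expansion are in Section~\ref{sec:coeff}. In Section~\ref{sec:prelim} we reduce the problem to operators on $\Gamma$ and find the asymptotics of the basic boundary kernel. Theorem~\ref{thm:main} is proved in Section~\ref{sec:hole}, and Theorem~\ref{thm:W} in Section~\ref{sec:widom}.

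\section{Lists of coefficients}\label{sec:coeff}

\subsection{Hermite functionals}

Let $\gamma(\xi)=e^{-\xi^2/2}/\sqrt{2\pi}$, and let $\He_j$ be the monic orthogonal polynomials for $\gamma$. Define
\[
\mathsf G(\xi):=\Bigl(\int_\xi^\infty\frac{\He_{m+i}(x)\He_{m+j}(x)}{\sqrt{(m+i)!\,(m+j)!}}\,\gamma(x)\,dx\Bigr)_{0\le i,j<q},
\qquad \cG_{m,q}:=\det\mathsf G .
\]
In particular, $\cG_{0,1}$ is the Gaussian tail. Put
\[
\varrho:=2mq-q^2,\qquad c_{m,q}:=(2\pi)^{-q/2}\prod_{j=0}^{q-1}\frac{j!^2}{(m+j)!}.
\]

\begin{lemma}\label{lem:G}
As $\xi\to+\infty$,
\[
\cG_{m,q}(\xi)=c_{m,q}\,\xi^{\varrho}e^{-q\xi^2/2}\Bigl(1+\frac{mq^2-q(m-q)^2}{\xi^2}+\bO(\xi^{-4})\Bigr).
\]
\end{lemma}

\begin{proof}
By Andr\'eief's identity,
\[
\cG_{m,q}(\xi)=\frac1{q!\prod_j(m+j)!}\int_{(\xi,\infty)^q}\det(\He_{m+j}(x_i))^2\prod_i\gamma(x_i)\,dx_i .
\]
The determinant equals $e^{-\nabla^2/2}f$, where $f=\prod_{i<j}(x_j-x_i)\prod_ix_i^m$, and
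\[
\nabla^2f/f=m(m-1)\sum_ix_i^{-2}-2m\sum_{i<j}(x_ix_j)^{-1}.
\]
Substitute $x_i=\xi+y_i/\xi$. The leading term is a Laguerre integral and gives $c_{m,q}\xi^\varrho e^{-q\xi^2/2}$. The relative corrections come in powers of $\xi^{-2}$. The first is the mean of $-mq(m-q)+2m\sum y_i-\frac12\sum y_i^2$ for the density proportional to $\prod_{i<j}(y_i-y_j)^2e^{-\sum y_i}$. This is the eigenvalue law of a square complex Wishart matrix, for which $\sum y_i$ and $\sum y_i^2$ have means $q^2$ and $2q^3$.
\end{proof}

The following integrals therefore converge:
\[
\mathcal I_{m,q}:=\int_{-\infty}^0\log\cG_{m,q}(\xi)\,d\xi+\int_0^\infty\log\frac{\cG_{m,q}(\xi)}{c_{m,q}\,\xi^\varrho e^{-q\xi^2/2}}\,d\xi .
\]

\subsection{The hole coefficients}

The coefficients of Theorem~\ref{thm:main} are
\begin{gather}
C_1:=\frac q{2\pi}\int_Uw\,dx\,dy,\qquad C_2:=\frac{\varrho\,|U|}{2\pi},\label{eq:C12}\\
C_3:=\frac{\varrho}{2\pi}\int_\Gamma(\nu\log\nu-\nu)\,ds+\frac{|U|}\pi\log c_{m,q},\label{eq:C3}\\
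C_4:=\frac{|\Gamma|}{2\pi}\,\mathcal I_{m,q},\qquad C_5:=\frac{q^3+q}6+\frac{mq(m-q)}2 .\label{eq:C45}
\end{gather}
We abbreviate
\[
\cA_{m,q}(n,U):=C_1n^2+C_2n\log n+C_3n+C_4\sqrt n+C_5\log n .
\]

\subsection{The Ginibre disk}

\begin{theorem}[\cite{C24}; {\cite[Theorem~1.8]{N26}} with potential $|z|^2$]\label{thm:disk}
Let $0<\rho<1$. As $n\to\infty$,
\[
\log\cP_{0,1}(\sqrt n\,\rho\D)=-\frac{\rho^4}4n^2-\frac{\rho^2}2n\log n+\rho^2\bigl(1-\log(\rho\sqrt{2\pi})\bigr)n+\rho\,\mathcal I_{0,1}\sqrt n+\frac13\log n+\bO(1).
\]
\end{theorem}

The right side is $\cA_{0,1}(n,\rho\D)+\bO(1)$. The cited theorems concern the $n$-point ensemble, whose hole probability is $\prod_{j<n}\int_{n\rho^2}^\infty x^je^{-x}dx/j!$. For the infinite process the product runs over all $j\ge0$, which changes it by a factor $1+\bO(e^{-cn})$.

\section{Proof strategy and preliminary asymptotics}\label{sec:prelim}

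\subsection{Exact factorization}\label{sec:exact}

Put $R=\sqrt n$ and $h=1/R$. After a dilation, the hole is $U$ and the Landau levels are the spaces $A^{*j}\cF$, where
\[
A=h\Bigl(\bar\partial+\frac{nz}2\Bigr),\quad A^*=h\Bigl(-\partial+\frac{n\bar z}2\Bigr),\quad [A,A^*]=1,\quad
\cF=\{fe^{-n|z|^2/2}\in L^2:f\text{ entire}\}.
\]
The map
\begin{equation}\label{eq:F}
(u_0,\dots,u_{q-1})\longmapsto F=A^{*m}F_0,\qquad F_0=\sum_{j=0}^{q-1}\frac{A^{*j}u_j}{\sqrt{(m+j)!}},
\end{equation}
is an isometry of $\cF^q$ onto the sum of the filled levels. Let $(F,G)_e=R\int_{\C\setminus U}F\bar G\,dx\,dy$. The hole probability is the Fredholm determinant of the form $\|F\|_e^2$ relative to the form $R\int_\C|F|^2dx\,dy$. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the product and norm of $L^2(\Gamma,ds)$. Green's formula reads
\begin{equation}\label{eq:green}
(A^*F,G)_e=(F,AG)_e+\tfrac12\langle\bar NF,G\rangle .
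\end{equation}

Near $\Gamma$ use the coordinates $z=z(s)+tN(s)$, $|t|\le\delta$, with Jacobian $J=1+\kappa t$, and let $\Gamma_t$ be the parallel curves. Write $|z|^2-w=2\re g$ with $g$ holomorphic in $U$. Choose a real $\vartheta\in C_c^\infty(\C)$ with $\vartheta=\im g$ on $\Gamma$ and $\partial_t\vartheta=\im(\bar zN)$ for $|t|\le\delta$. We multiply all functions by $e^{-in\vartheta}$ and keep the names $A,A^*$ for the conjugated operators. Elements of $\cF$ now restrict to $fe^{-ng}$ on $\Gamma$, so their restrictions are dense in $\ran\Pi$. Since $2\bar N\bar\partial=\partial_t+iJ^{-1}\partial_s$, we get
\begin{equation}\label{eq:AP}
2\bar NA=h\partial_t+J^{-1}P_t,\quad 2NA^*=-h\partial_t+J^{-1}P_t,\quad P_t=ih\partial_s+R(\nu+2t+\kappa t^2).
\end{equation}
For a function $G$, put $\widehat G(t)=J^{1/2}G(\cdot,t)$, so that the outer collar contributes $R\int_0^\delta\|\widehat G\|^2dt$ to $\|G\|_e^2$. In these variables $2\bar NA$ and its formal adjoint $2A^*N$ become $h\partial_t+M$ and $-h\partial_t+M$, where
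\[
M=\widetilde P-\frac{h\kappa}{2J},\qquad \widetilde P=J^{-1/2}P_tJ^{-1/2}.
\]
Adding the identities in \eqref{eq:AP} and using $[A,A^*]=1$, we see that $G_{r,i}:=N^{r-i}\widehat{A^{*r}A^iG}$ satisfies
\begin{equation}\label{eq:rec}
G_{r+1,i}=\bigl(\widetilde P+(r-i)h\kappa/J\bigr)G_{r,i}-G_{r,i+1}-rG_{r-1,i}.
\end{equation}
In particular, if $Au=0$, then $N^r\widehat{A^{*r}u}=d_r\widehat u$, where
\begin{equation}\label{eq:d}
d_0=1,\qquad d_{r+1}=(\widetilde P+rh\kappa/J)d_r-rd_{r-1}.
\end{equation}

Put $\varphi_j=\bar N^j\widehat u_j$. For $j\ge i$, apply Green's formula outside $\Gamma_t$ to the product of $A^{*(m+j)}u_j$ and $A^{*(m+i)}u_i$, moving one factor $A^*$ at a time. Each boundary term is a constant multiple of some $\langle\bar N^jd_rN^j\varphi_j,\bar N^id_{r'}N^i\varphi_i\rangle$, and the last interior term vanishes unless $i=j$. This gives a symmetric matrix $B(t)$ of differential operators in $s$ such that
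\begin{equation}\label{eq:B}
\|F\|_{e,t}^2=\sum_j\|u_j\|_{e,t}^2+\langle B(t)\varphi(t),\varphi(t)\rangle,
\end{equation}
where the index $t$ means integration outside $\Gamma_t$.

Let $\mathsf A$ be the compression of $\mathbf 1_{\C\setminus U}$ to $\cF$. It is injective and $1-\mathsf A$ is of trace class, so it is invertible. Let $\mathsf r:\cF\to L^2(\Gamma)$ be restriction. The \emph{boundary kernel} is $K=\mathsf r\mathsf A^{-1}\mathsf r^*$. Equivalently,
\begin{equation}\label{eq:K}
\langle K\phi,\phi\rangle=\sup_{0\neq u\in\cF}|\langle u,\phi\rangle|^2/\|u\|_e^2 .
\end{equation}
For an operator on $L^2(\Gamma)$, the corresponding bold letter denotes its twisted $q$-fold copy, for example $\mathbf K=\diag(\bar N^jKN^j)_{0\le j<q}$. By \eqref{eq:B} and cyclicity of the determinant,
\begin{equation}\label{eq:factor}
\cP_{m,q}(\sqrt n\,U)=\cP_{0,1}(\sqrt n\,U)^q\,\det(I+\mathbf KB(0)).
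\end{equation}
Theorem~\ref{thm:main} thus follows from the next two theorems.

\begin{theorem}[Lowest level]\label{thm:lowest}
We have $\log\cP_{0,1}(\sqrt n\,U)=\cA_{0,1}(n,U)+\bO(1)$.
\end{theorem}

\begin{theorem}[Boundary determinant]\label{thm:ratio}
We have
\[
\log\det(I+\mathbf KB(0))=\cA_{m,q}(n,U)-q\cA_{0,1}(n,U)+\cW_n+\bO(1).
\]
\end{theorem}

Both rest on the description of $K$ in Lemma~\ref{lem:K}. All estimates in this section hold for real $n$, uniformly over compact smooth families of domains.

\subsection{Symbols and the Szeg\H{o} projection}

An operator on $\Gamma$ is \emph{tempered} if each of its norms $H^{-\ell}\to H^\ell$ between Sobolev spaces is bounded by some power of $R$. It is \emph{negligible} if all these norms are $\bO(h^\infty)$. The sign $\equiv$ means equality modulo negligible operators.

Let $\omega=2\pi/|\Gamma|$. For $b(s,\xi)=\sum_lb^{(l)}(\xi)e^{i\omega ls}$, put
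\[
\Op(b)=\sum_le^{i\omega ls}\,b^{(l)}(P_t-h\omega l/2).
\]
On the universal cover of $\Gamma$, this operator has the kernel
\begin{equation}\label{eq:kernel}
\frac R{2\pi}\exp\Bigl(in\int_{s'}^s(\nu+2t+\kappa t^2)\Bigr)\int e^{-iR(s-s')\xi}\,b\Bigl(\frac{s+s'}2,\xi\Bigr)d\xi .
\end{equation}
So $\Op$ is the semiclassical Weyl quantization, conjugated by a unimodular function, and the usual rules for products, parametrices and lower bounds apply \cite{H85,Z12}. We use the same letter for a symbol and its operator, and $\#$ for the product of symbols. For example, $\widetilde P$ has the symbol $\eta:=\xi/J$. Differentiation of \eqref{eq:kernel} shows that $h\,\frac d{dt}\Op(b)$ has the symbol
\begin{equation}\label{eq:dt}
2J\partial_\xi b+h\partial_tb+\sum_{p\ge1}c_ph^{2p}(\partial_s^{2p}J)\,\partial_\xi^{2p+1}b,
\end{equation}
in the sense of asymptotic sums, with numerical constants $c_p$.

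Let $S^r$ be the class of symbols with $|\partial_{s,t}^i\partial_\xi^jb|\le C_{ij}(1+|\xi|)^{r-j}$ uniformly in $h$. A symbol in $\bigcup_{r'}S^{r'}$ has \emph{order $r$ at $+\infty$} if it satisfies the estimates of $S^r$ for $\xi\ge0$. We write $b\in\cS^r$ if there are $h$-independent symbols $b_p$ of order $r-p$ at $+\infty$, and a number $r'$, such that $b-\sum_{p<\ell}h^pb_p\in h^\ell S^{r'-\ell}$ for every $\ell$. We write $b\in\cS_+^r$ if, in addition, the $b_p$ and the normalized remainders decrease rapidly, with all derivatives, as $\xi\to-\infty$. Orders add under products, and $\cS_+=\bigcup_r\cS^r_+$ is an ideal. Put $\cS^{-\infty}=\bigcap_r\cS^r$.

At $t=0$ we write $P=P_0$. There we call $b$ \emph{universal} if its first two terms have the form $b_0(\xi)+h\kappa(s)b_1(\xi)$, with $b_0$ and $b_1$ independent of $U$. This property is preserved by products, adjoints, parametrices and conjugation by $N$. From now on, the index $1$ on a universal symbol refers to the coefficient of $h\kappa$.

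Set $\Pi_j=\bar N^j\Pi N^j$, $c_\nu=\frac14\min\nu$ and $C_\nu=2\max\nu$. The next lemma says that $\Pi_j$ acts as the cutoff to $\xi<R\nu(s)$. Accordingly, put
\[
b^\flat(s):=b(s,R\nu(s)),\qquad \mathcal V[b]:=\frac R{2\pi}\int_\Gamma\int_{-\infty}^{R\nu(s)}b(s,\xi)\,d\xi\,ds .
\]

\begin{lemma}\label{lem:szego}
Let $t=0$, and let $b$ have order $r$ at $+\infty$.
\begin{enumerate}
\item[\rm(a)] If $b=0$ for $\xi\ge3c_\nu R$, the product of $\Op(b)$, on either side, with $\Pi_j^\perp$ or with a fixed smoothing operator is negligible. If $b=0$ for $\xi\le C_\nu R$, the same holds with $\Pi_j$ in place of $\Pi_j^\perp$.
\item[\rm(b)] For each $\ell$ there is $\ell'$ such that $\Op(b)-b^\flat=\bO(R^{r-2})$ as a map $H^{\ell'}\to H^\ell$. Moreover, $[\Pi_j,\Op(b)-b^\flat]=\bO(R^{r-2})$ as a map $H^{-\ell}\to H^\ell$.
\item[\rm(c)] If $b$ and its derivatives decrease rapidly as $\xi\to-\infty$, then $\Pi_j\Op(b)$ is tempered and
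\[
\Tr\bigl(\Pi_j\Op(b)\bigr)=\mathcal V[b]+\frac{2j+1}{4\pi}\int_\Gamma\kappa\,b^\flat\,ds+\bO(R^{r-2}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\psi^{-1}(z(s))=e^{i\theta(s)}$ and $N=e^{i\phi(s)}$. By conformal covariance, $\Pi_j$ has the kernel
\[
\frac i{4\pi}\,e^{-i(j+\frac12)(\phi(s)-\phi(s'))}\frac{\sqrt{\theta'(s)\theta'(s')}}{\sin\frac12(\theta(s)-\theta(s')+i0)} .
\]
Near the diagonal this is $i/(2\pi(s-s'+i0))$ plus a smooth function whose diagonal value is $(2j+1)\kappa/4\pi$. Hence, with $D=-i\partial_s$,
\begin{equation}\label{eq:PiD}
\Pi_j=\mathbf 1_{[0,\infty)}(D)+\Sigma_j,\qquad\Sigma_j\text{ smoothing},\qquad \Sigma_j(s,s)=\frac{(2j+1)\kappa}{4\pi}-\frac1{2|\Gamma|}.
\end{equation}

Suppose first that $b$ is supported in $c_\nu R\le\xi\le2C_\nu R$. Substitute $\xi=R(\nu(\frac{s+s'}2)-\zeta)$ in \eqref{eq:kernel}. The midpoint rule for $\int_{s'}^s\nu$ has a cubic error. So $R^{-r}\Op(b)$ is an ordinary semiclassical operator with parameter $1/n$ and Weyl symbol $\mathsf c+\bO(n^{-2})$, where $\mathsf c(s,\zeta)=R^{-r}b(s,R(\nu-\zeta))$. In the Fourier basis, the operator with symbol $\mathsf c$ has the entries
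\[
\mathsf c^{(l-l')}\Bigl(\frac{\omega(l+l')}{2n}\Bigr)=\mathsf c^{(l-l')}(0)+\bO\Bigl(\frac{|l|+|l'|}n(1+|l-l'|)^{-\infty}\Bigr).
\]
With \eqref{eq:PiD}, this proves (b). The Euler--Maclaurin formula gives
\[
\sum_{l\ge0}\mathsf c^{(0)}(\omega l/n)=\frac n\omega\int_0^\infty\mathsf c^{(0)}d\zeta+\frac12\mathsf c^{(0)}(0)+\bO(1/n),
\]
and $\Sigma_j$ contributes $\int\Sigma_j(s,s)\mathsf c(s,0)\,ds+\bO(1/n)$ to the trace. This proves (c) for such $b$.

In the situation of (a), choose a fixed smooth step function $\chi_1$ such that $\chi_1(\xi/R)=1$ within distance $c_\nu R/4$ of the support of $b$, and $\chi_1=0$ near $[\min\nu,\max\nu]$. The rapid decay of $b^{(l)}$ in $l$ gives $\Op(b)\equiv\chi_1(P/R)\Op(b)\chi_1(P/R)$. By the same substitution, $\chi_1(P/R)$ is a semiclassical operator with parameter $1/n$. It is microlocally supported in $\zeta\ge c>0$ in the first case, and in $\zeta\le-c$ in the second. Together with \eqref{eq:PiD}, this proves (a), and (b) for these symbols. In the first case, (c) follows by Poisson summation, because $\Tr\Op(b)$ is the sum of $b^{(0)}$ over the spectrum of $P$, a progression of step $h\omega$. In the second case, (c) follows from (a). A partition of unity in $\xi/R$ completes the proof.
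\end{proof}

The kernel of $\Pi$ also gives, for smooth matrix functions $f_1,f_2$,
\begin{equation}\label{eq:comm}
\Tr\bigl(f_1[f_2,\Pi]\bigr)=\frac i{2\pi}\int_\Gamma\tr(f_1f_2')\,ds .
\end{equation}

\subsection{Uniform asymptotics of the boundary kernel}

Put $k_0=2\gamma/\cG_{0,1}=-2(\log\cG_{0,1})'$. Then
\begin{equation}\label{eq:k0}
2k_0'=k_0^2-2\xi k_0,\qquad k_0(\xi)-\xi\ge c(1+|\xi|),
\end{equation}
and $k_0-2\xi$ has order $-1$ at $+\infty$. Fix a smooth $\chi:\mathbb R\to[0,1]$ with $\chi=1$ on $(-\infty,0]$ and $\chi=0$ on $[1,\infty)$. Inverses of compressions are extended by zero on $\ran\Pi^\perp$.

\begin{lemma}\label{lem:K}
There is a real symbol $k\in\cS_+^1$, defined for $0\le t\le\delta$, whose operator satisfies
\begin{equation}\label{eq:riccati}
h\frac{dk}{dt}-k^2+kM+Mk\equiv0 .
\end{equation}
At $t=0$ it is universal, and
\begin{equation}\label{eq:kexp}
k=k_0-h\kappa k_0'+h\kappa\,\mathsf e(\xi)\mod h^2\cS_+^{-3},\qquad \mathsf e\in\cS_+^{-2}.
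\end{equation}
For large $n$, the operator $a:=(k+\chi(P_t))^{-1}$ is positive. Modulo a negligible operator it has a symbol in $\cS^{-1}$, with $a-1\in\cS_+$. At $t=0$,
\begin{equation}\label{eq:Kasym}
K\equiv T(a)^{-1}-\chi(P),\qquad\|T(a)^{-1}\|=\bO(R).
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: the symbol.} We use the Riccati construction familiar from Dirichlet-to-Neumann maps \cite{LU89}. Let $\mathcal R(k)$ be the symbol of the left side of \eqref{eq:riccati}. For $k_\circ=2\eta-2h\kappa/J=2M-h\kappa/J$, formula \eqref{eq:dt} gives
\[
\mathcal R(k_\circ)=\Bigl(4-\frac{2h\kappa\eta}J+\frac{2h^2\kappa^2}{J^2}\Bigr)+\Bigl(\frac{2h\kappa}JM-\frac{h^2\kappa^2}{J^2}\Bigr)=4 .
\]
Start from $k_0(\eta)-h\kappa J^{-1}k_0'(\eta)$. This symbol lies in $\cS_+^1$ and differs from $k_\circ$ by an element of $\cS^{-1}$, so its residual lies in $\cS_+^0$. By \eqref{eq:k0} the residual has no term of order $h^0$, and hence lies in $h\cS_+^{-1}$.

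Suppose that the residual lies in $h^p\cS_+^{-p}$ and has first term $h^p\rho_p$. Add $h^pe_p$ to the symbol, where
\[
e_p(\eta)=\frac12\int_\eta^\infty\exp\Bigl(-\int_\eta^{\eta'}(k_0(y)-y)\,dy\Bigr)\rho_p(\eta')\,d\eta'
\]
solves $2\partial_\eta e_p-2(k_0-\eta)e_p=-\rho_p$. By \eqref{eq:k0}, $e_p\in\cS_+^{-p-1}$; its derivatives are estimated by differentiating the equation. The new residual lies in $h^{p+1}\cS_+^{-p-1}$. An asymptotic sum gives \eqref{eq:riccati}. At $t=0$, $\rho_1$ is $\kappa$ times a function of $\xi$ independent of $U$, which gives \eqref{eq:kexp}. Since $k_0(\eta)+\chi(\xi)\asymp\max(1,\xi)$, we have $k+\chi(P_t)\ge c>0$, and the parametrix construction gives the claims about the symbol of $a$.

\emph{Step 2: an exterior minimization.} For $\phi\in C^\infty(\Gamma)$, let $\mathcal E[\phi]$ be the infimum of $\|A^*F\|_e^2$ over smooth compactly supported $F$ on $\C\setminus U$ with $F=2N\phi$ on $\Gamma$. We claim that
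\begin{equation}\label{eq:E}
\mathcal E[\phi]=\langle k(0)\phi,\phi\rangle+\bO(h^\infty)\|\phi\|^2 .
\end{equation}
Put $\mathsf L=-h\partial_t+M$. If $y_1(t)$ vanishes near $t=\delta$, integration by parts gives
\begin{equation}\label{eq:square}
R\!\int_0^\delta\!\langle\mathsf Ly_1,\mathsf Ly_2\rangle\,dt
=\langle k(0)y_1(0),y_2(0)\rangle+R\!\int_0^\delta\!\Bigl(\langle(\mathsf L-k)y_1,(\mathsf L-k)y_2\rangle+\langle\mathcal R(k)y_1,y_2\rangle\Bigr)dt .
\end{equation}
By \eqref{eq:k0} and G\aa rding's inequality, $k-M\ge c>0$. The problem $hy'=(M-k)y$, $y(0)=\phi$, therefore has a smooth solution \cite[Section~23.1]{H85}, and $\|y(t)\|\le e^{-ct/h}\|\phi\|$. Let $\tau(t)$ be a cutoff equal to $1$ near $0$ and to $0$ near $\delta$. Define $F$ by $\widehat F=2N\tau y$. Then $(\mathsf L-k)(\tau y)=-h\tau'y$ is exponentially small, and \eqref{eq:square} shows that $\|A^*F\|_e^2$ equals the right side of \eqref{eq:E}.

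Any other competitor is $F+G$ with $G=0$ on $\Gamma$, and then $\|A^*G\|_e^2=\|AG\|_e^2+\|G\|_e^2$. Write $\widehat G=2Ny_2$. Since $J^{-1}P_t=\bar NA+NA^*$ and $k\in S^1$, we get $R\int_0^\delta\|ky_2\|^2dt\le C\|A^*G\|_e^2$. So \eqref{eq:square} with $y_1=\tau y$ gives $(A^*F,A^*G)_e=\bO(h^\infty)\|\phi\|\,\|A^*G\|_e$. This proves \eqref{eq:E}.

\emph{Step 3: duality.} For smooth $\phi$,
\begin{equation}\label{eq:dual}
\langle K\phi,\phi\rangle=\inf\bigl\{\mathcal E[\phi+\phi']:\ \phi'\in\ran\Pi^\perp\text{ smooth}\bigr\}.
\end{equation}
Indeed, if $F=2N(\phi+\phi')$ on $\Gamma$ and $u\in\cF$, then $(u,A^*F)_e=\langle u,\phi\rangle$ by \eqref{eq:green}. By \eqref{eq:K}, this gives the inequality $\le$.

For the converse, let $u$ be the element of least norm in the $L^2$ closure of the affine set of these $A^*F$. It is orthogonal to $A^*G$ whenever $\bar NG|_\Gamma\in\ran\Pi^\perp$. Test functions supported away from $\Gamma$ give $Au=0$. So, in the original gauge, $u=fe^{-n|z|^2/2}$ with $f$ holomorphic outside $\overline U$. Next let $G$ be $\bar z^je^{n|z|^2/2}$, $j\ge0$, times a radial cutoff equal to $1$ on a large disk. It is admissible, since in the new gauge $\bar NG=\overline{Nz^je^{ng}}$ on $\Gamma$. As $A^*$ annihilates $\bar z^je^{n|z|^2/2}$, orthogonality says that $\oint fz^jdz=0$ on large circles. Hence $f$ extends to an entire function and $u\in\cF$. Finally $\|u\|_e^2=(u,A^*F)_e=\langle u,\phi\rangle$, so $\langle K\phi,\phi\rangle\ge\|u\|_e^2$.

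\emph{Step 4: conclusion.} Lemma~\ref{lem:szego}(a) gives $\|T(a^{-1})\|=\bO(R)$. Since $\|\phi\|^4\le\langle a\phi,\phi\rangle\langle a^{-1}\phi,\phi\rangle$, also $\|T(a)^{-1}\|=\bO(R)$. The identity
\[
T(a)^{-1}-\Pi=T(1-a)+T(1-a)T(a)^{-1}T(1-a)
\]
shows that $T(a)^{-1}-\Pi$ is tempered. So is $\Pi-\chi(P)$. Let $\phi\in\ran\Pi$ be smooth. By \eqref{eq:E}, $\chi(P)\Pi^\perp\equiv0$ and $a^{-1}\ge c$,
\[
\mathcal E[\phi+\phi']+\langle\chi(P)\phi,\phi\rangle=(1+\bO(h^\infty))\langle a^{-1}(\phi+\phi'),\phi+\phi'\rangle
\]
uniformly in $\phi$ and $\phi'$. The last form is minimal at $\phi+\phi'=aT(a)^{-1}\phi$, with value $\langle T(a)^{-1}\phi,\phi\rangle$. Since $K=\Pi K\Pi$, formula \eqref{eq:dual} gives \eqref{eq:Kasym} with an error $\bO(h^\infty)$ in operator norm. By interpolation, the error is negligible once we know that $K$ is tempered.

To see this, let $U'$ be the $2/n$-neighbourhood of $U$, with associated functions $w',g'$, and let $u=fe^{-n|z|^2/2}\in\cF$. The mean value inequality on disks of radius $1/n$ gives $|u|\le Cn\|u\|_e$ on $\partial U'$. Now $|u|=|fe^{-ng'}|e^{-nw'/2}$ in $U'$, and $w'=\bO(1/n)$ within distance $1/n$ of $\Gamma$. By the maximum principle, $|u|\le Cn\|u\|_e$ there too. Cauchy's estimates then bound every derivative of $u$ on $\Gamma$ by a power of $n$ times $\|u\|_e$. By \eqref{eq:K}, $K$ is tempered.
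\end{proof}

\section{Proofs of the hole-probability asymptotics}\label{sec:hole}

\subsection{Proof of Theorem~\ref{thm:lowest}}

Join $\frac12\D$ to $U$ by a smooth family $U_\theta$ of smooth Jordan domains. One may use a dilation, the maps $(\psi(\theta\zeta)-\psi(0))/\theta$, and a translation. If $v$ is the outward normal velocity, then
\begin{equation}\label{eq:hadamard}
\frac d{d\theta}\log\cP_{0,1}(\sqrt n\,U_\theta)=\Tr\Bigl(\mathsf A^{-1}\frac{d\mathsf A}{d\theta}\Bigr)=-R\Tr(vK).
\end{equation}
By \eqref{eq:Kasym},
\[
K\equiv k\Pi-\Pi^\perp k\Pi+T(a)^{-1}\Pi a\Pi^\perp a^{-1}\Pi .
\]
In $C^\infty(\Gamma)$ we have $k^\flat=2R\nu+\bO(R^{-1})$ and $a^\flat=(2R\nu)^{-1}+\bO(R^{-3})$. Write $\nu=|o|^2$ with $o$ and $1/o$ holomorphic in $U$ and smooth up to $\Gamma$. Then $T(1/\nu)^{-1}=o\Pi\bar o$, which is bounded on every Sobolev space. Lemma~\ref{lem:szego}(b), the bound $\|T(a)^{-1}\|=\bO(R)$ and the resolvent identity give $T(a)^{-1}=2R\,o\Pi\bar o+\bO(R^{-1})$ as a map $H^\ell\to L^2$, for large $\ell$. Using Lemma~\ref{lem:szego}(b) for the other factors as well, we obtain in trace norm
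\[
K=k\Pi+2R\,(o\Pi\bar o-\nu\Pi)+\bO(R^{-1}).
\]

Let $\Lambda$ be the Dirichlet-to-Neumann map of $U$. Since $(\arg o)'=\frac12\Lambda\log\nu$, formula \eqref{eq:comm} gives
\[
\re\Tr\bigl(v(o\Pi\bar o-\nu\Pi)\bigr)=-\frac1{4\pi}\int_\Gamma v\nu\,\Lambda\log\nu\,ds .
\]
Next, $\frac12(v\#k+k\#v)=vk$ modulo $h^2\cS_+^{-3}$, because $\partial_\xi^2k\in\cS_+^{-3}$. Also,
\[
\int_{-\infty}^{R\nu}k_0\,d\xi=-2\log\cG_{0,1}(R\nu)=n\nu^2+\log(2\pi n\nu^2)+\bO(1/n).
\]
Lemma~\ref{lem:szego}(c) and \eqref{eq:kexp} now give, with the absolute constant $c_0=\int_{\mathbb R}\mathsf e$,
\begin{equation}\label{eq:trvK}
R\Tr(vK)=\frac1{2\pi}\int_\Gamma v\Bigl[n^2\nu^2+n\bigl(\log(2\pi n\nu^2)-\kappa\nu-\nu\Lambda\log\nu\bigr)+c_0R\kappa\Bigr]ds+\bO(1).
\end{equation}
Here $-\kappa\nu$ is the sum of $-2\kappa\nu$, from $-h\kappa k_0'$, and $\kappa\nu$, from the curvature term in Lemma~\ref{lem:szego}(c).

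The $\theta$-derivative of $w$ is harmonic with boundary values $-2\nu v$, and $\partial_N^2w=4-2\kappa\nu$. So the derivative of $\nu$ along the moving boundary is $(2-\kappa\nu)v-\Lambda(\nu v)$. The derivative of $ds$ is $\kappa v\,ds$. By Green's identity and the symmetry of $\Lambda$,
\begin{gather*}
\frac d{d\theta}\int_Uw\,dx\,dy=-\int_\Gamma v\nu^2ds,\qquad \frac{d|U|}{d\theta}=\int_\Gamma v\,ds,\qquad\frac{d|\Gamma|}{d\theta}=\int_\Gamma v\kappa\,ds,\\
\frac d{d\theta}\int_\Gamma(\nu\log\nu-\nu)\,ds=\int_\Gamma v\,(2\log\nu-\kappa\nu-\nu\Lambda\log\nu)\,ds .
\end{gather*}
We integrate \eqref{eq:hadamard} using \eqref{eq:trvK}, and apply Theorem~\ref{thm:disk} with $\rho=\frac12$. The result is
\[
\log\cP_{0,1}(\sqrt n\,U)=\cA_{0,1}(n,U)-\frac{c_0+\mathcal I_{0,1}}{2\pi}\,(|\Gamma|-\pi)\sqrt n+\bO(1).
\]
Theorem~\ref{thm:disk} with $\rho=\frac13$ forces $c_0+\mathcal I_{0,1}=0$. \qed

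\subsection{The matrix symbol}

For vector functions, $T(\cdot)$ now denotes compression to the range of $\bPi=\diag(\Pi_j)$. For $0\le t\le\delta$, put
\[
Y:=\mathbf a(I+\mathbf kB)=\mathbf a+B-\mathbf a\boldsymbol\chi B,
\]
where $\boldsymbol\chi$ is the twisted copy of $\chi(P_t)$. Then $Y-I\in\cS_+$, and $Y=\mathbf a+B$ modulo $\cS^{-\infty}$. At $t=0$, formula \eqref{eq:Kasym} and $\bPi^\perp\boldsymbol\chi\equiv0$ give
\begin{equation}\label{eq:KBY}
\bPi+\mathbf KB\bPi\equiv T(\mathbf a)^{-1}T(Y).
\end{equation}

For $q\ge2$ the leading entries of $Y$ at $\xi=+\infty$ form a matrix of rank one. We remove this degeneracy by passing to the Cauchy data of the function $F_0$ in \eqref{eq:F},
\[
\Phi_j:=\frac{\sqrt{(m+j)!}}{j!}\,\bar N^j\,\widehat{A^jF_0},\qquad 0\le j<q .
\]
Identify $\Phi\in\C^q$ with the polynomial $p_\Phi(y)=\sum_j\Phi_jy^j/\sqrt{(m+j)!}$, and let $\sS$ be the matrix of $d/dy$. Since $Au_j=0$ and $A^qF_0=0$,
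\begin{equation}\label{eq:evol}
h\partial_t\varphi=-\mathbf M\varphi,\qquad h\partial_t\Phi=-(\mathbf M-2\sS)\Phi .
\end{equation}
By \eqref{eq:d}, $\Phi=E\varphi$, where $E$ is upper triangular with unit diagonal and $E_{ij}$ is a constant multiple of $\bar N^jd_{j-i}N^j$. By \eqref{eq:rec}, $N^m\widehat F=b\Phi$ for a row of differential operators with $j$th entry in $\cS^{m-j}$. The principal symbol of this entry is $b_{*,j}\eta^{m-j}+\bO(\eta^{m-j-2})$, where $b_*\Phi=((1-\partial_y)^mp_\Phi)(0)$. Define
\[
\widetilde E:=I+\Op\bigl((1-\chi)(E-I)\bigr),\qquad Z:=(\widetilde E^*)^{-1}Y\widetilde E^{-1},\qquad r_j:=m-j-\tfrac12 .
\]
The inverse of $\widetilde E$ is a finite geometric series. We have $Z-I\in\cS_+$ and $Z-Z^*\in\cS^{-\infty}$. At $t=0$ the symbols of $d_r$ and $k$ are universal, hence so is $Z$. We write its first two terms as $Z_0(\xi)+h\kappa Z_1(\xi)$.

\begin{lemma}\label{lem:Z}
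We have $Z_{ij}\in\cS^{r_i+r_j}$. The matrix $Z_0(\xi)$ is positive definite for every $\xi$, and
\begin{equation}\label{eq:detZ}
\det Z_0=\frac{\cG_{m,q}}{\bigl((k_0+\chi)\,\cG_{0,1}\bigr)^q}.
\end{equation}
As $\xi\to+\infty$,
\begin{gather}
(Z_0)_{ij}=\xi^{r_i+r_j}\bigl((Z_*)_{ij}+\bO(\xi^{-2})\bigr),\qquad
\Phi^*Z_*\Phi=\frac12\int_0^\infty|(1-\partial_y)^mp_\Phi|^2e^{-y}dy,\label{eq:Zstar}\\
\tr(Z_0^{-1}Z_1)=q(m-q)^2\xi^{-1}+\bO(\xi^{-3}).\label{eq:Z1}
\end{gather}
The error $\bO(\xi^{-2})$ in \eqref{eq:Zstar} has order $-2$ at $+\infty$ as a symbol.
\end{lemma}

\begin{proof}
Differentiating \eqref{eq:B} and $\Phi=E\varphi$ in $t$, and using \eqref{eq:evol}, we get
\begin{equation}\label{eq:lyapB}
-h\frac{dB}{dt}+\mathbf MB+B\mathbf M=E^*b^*bE-I,\qquad h\frac{dE}{dt}=E\mathbf M-(\mathbf M-2\sS)E .
\end{equation}
These are operator identities. Indeed, their derivation needs only Green's formula on thin strips, and functions $u_j$ with $Au_j$ vanishing to infinite order on $\Gamma_t$. By Borel's lemma, such functions take arbitrary smooth values on $\Gamma_t$.

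By \eqref{eq:d}, the principal symbol of $bE$ at $t=0$ is the row $(\He_{m+j}(\xi)/\sqrt{(m+j)!})_j$. The principal part of the first identity is therefore $(2\gamma B_0)'=(\mathsf G-\cG_{0,1}I)'$. As $B_0$ is a polynomial, $2\gamma B_0=\mathsf G-\cG_{0,1}I$. Hence $I+k_0B_0=\mathsf G/\cG_{0,1}$, which gives positivity and \eqref{eq:detZ}.

Equation \eqref{eq:riccati} gives $-h\,d\mathbf a/dt+\mathbf{Ma}+\mathbf{aM}=I$ modulo $\cS^{-\infty}$. Together with \eqref{eq:lyapB}, this yields
\begin{equation}\label{eq:lyap}
-h\frac{dZ}{dt}+(\mathbf M-2\sS)^*Z+Z(\mathbf M-2\sS)=b^*b\mod\cS^{-\infty}.
\end{equation}
Let $f$ be the coefficient of $h^p$ in $Z_{ij}$. By \eqref{eq:dt}, \eqref{eq:lyap} and induction on $p+i+j$, the symbol $2\eta f-2J\partial_\xi f$ has order $2m-i-j-p$ at $+\infty$. Since $f$ has some finite order and $\eta^{-1}\partial_\xi$ lowers orders by $2$, it follows that $f$ has order $2m-1-i-j-p$. This proves the first claim.

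For $p=0$, the same induction gives the expansion in \eqref{eq:Zstar}, where $Z_*$ solves $(I-2\sS)^*Z_*+Z_*(I-2\sS)=b_*^*b_*$. The unique solution is $\frac12\int_0^\infty e^{y\sS^*}b_*^*b_*e^{y\sS}e^{-y}dy$. This is the stated matrix, because $e^{y\sS}$ translates polynomials by $y$.

Since $Z_1$ does not depend on $U$, we may prove \eqref{eq:Z1} for the unit disk, where all symbols can be taken independent of $s$. Constant vectors $\varphi$ correspond to $\xi=R$ and to $u_j=\varphi_jz^je^{-n(|z|^2-1)/2}$. By \eqref{eq:K} and \eqref{eq:Kasym}, $2\pi\varphi^*\mathbf a(R)\varphi=\sum_j\|u_j\|_e^2+\bO(h^\infty)$. By \eqref{eq:B}, $2\pi Y(R)$ is then, up to $\bO(h^\infty)$, the Gram matrix for $(\cdot,\cdot)_e$ of the functions
\[
\frac{R^{-j}(R\bar z)^m}{\sqrt{(m+j)!}}\,(y^j+\text{lower powers of }y)\,e^{-y/2},\qquad y=n(|z|^2-1).
\]
With the Wishart mean from the proof of Lemma~\ref{lem:G}, we get
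\[
\det Z(R)=\det Y(R)=\mathrm{const}\cdot R^\varrho\bigl(1+mq^2R^{-2}+\bO(R^{-4})\bigr).
\]
On the other hand, $\det Z(R)=\det Z_0(R)\bigl(1+R^{-1}\tr(Z_0^{-1}Z_1)(R)+\bO(R^{-4})\bigr)$. Comparison with \eqref{eq:detZ} and Lemma~\ref{lem:G} proves \eqref{eq:Z1}, since $R$ is an arbitrary large real number.
\end{proof}

\subsection{The contribution at the Hardy cutoff}\label{sec:edge}

From now on $t=0$. For real $\lambda$ put
\[
V_\lambda=\exp(\lambda\bar zN\sS),\qquad \sH_\lambda=\bPi^\perp V_\lambda T(V_\lambda)^{-1}.
\]
Conjugation by $\diag(N^j)$ turns $\bPi$ into $\Pi$ and $V_\lambda$ into $\exp(\lambda\bar z\sS)$. Hence $V_\lambda^*$ and its inverse preserve $\ran\bPi$, and $T(V_\lambda)^{-1}=T(V_\lambda^{-1})$. The operator $\sH_\lambda$ is a polynomial in $\lambda$ with smoothing coefficients, and its graph is $V_\lambda\ran\bPi$.

Let $\Psi=\bPi+\sH_n$, and let $\Theta=\Psi(\Psi^*\Psi)^{-1/2}$ be its isometric part. For a bounded positive invertible operator $X$, set $\sD(X)=\Theta^*X\Theta\,T(X^{-1})$. With $\cJ=\Theta-\bPi$,
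\begin{equation}\label{eq:Dm1}
\sD(X)-\bPi=(\cJ^*X\bPi+\bPi X\cJ+\cJ^*X\cJ)\,T(X^{-1})-\bPi X\bPi^\perp X^{-1}\bPi .
\end{equation}
If $[\bPi,X]$ is of trace class, then so is \eqref{eq:Dm1}, and
\begin{equation}\label{eq:split}
\det\bigl(\Psi^*X\Psi\,T(X^{-1})\bigr)=\det(I+\sH_n^*\sH_n)\det\sD(X).
\end{equation}

Let $x_\infty=\diag(\nu^{r_j})Z_*\diag(\nu^{r_j})$. After conjugation by $\diag(N^j)$, the matrix $V_n^*x_\infty V_n$ represents the form
\[
p\longmapsto\frac{\nu^{2m-1}}2\int_0^\infty\bigl|(1-\partial_y)^m\bigl[p(n\bar z+y\bar N/\nu)\bigr]\bigr|^2e^{-y}dy .
\]
This is \eqref{eq:sigma} up to a constant change of basis. Moreover,
\[
T(V_n^*x_\infty V_n)=T(V_n)^*\Psi^*x_\infty\Psi\,T(V_n),\qquad
T\bigl((V_n^*x_\infty V_n)^{-1}\bigr)=T(V_n)^{-1}T(x_\infty^{-1})(T(V_n)^*)^{-1}.
\]
So the operator in \eqref{eq:W} is similar to $\Psi^*x_\infty\Psi\,T(x_\infty^{-1})$, and
\begin{equation}\label{eq:Wsplit}
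\cW_n=\log\det(I+\sH_n^*\sH_n)+\log\det\sD(x_\infty).
\end{equation}

\begin{lemma}\label{lem:edge}
Let $x\in S^0$ be a Hermitian matrix symbol with $x\ge c>0$ and $\partial_sx\in hS^{-1}$. Assume that $x-I$ and its derivatives decrease rapidly as $\xi\to-\infty$, and that $x^\flat=x_\infty+\bO(1/n)$ in $C^\infty(\Gamma)$. Then $X=\Op(x)$ satisfies
\[
\log\det(\Psi^*X\Psi)=\mathcal V[\log\det x]+\cW_n+\bO(1).
\]
\end{lemma}

\begin{proof}
The operators $X_\theta=I+\theta(X-I)$, $0\le\theta\le1$, are uniformly positive. Let $x_\theta$ be their symbols. Since $\partial_sx\in hS^{-1}$, the symbols of $X_\theta^{-1}$ and $X_\theta^{-1}(X-I)$ are $x_\theta^{-1}$ and $x_\theta^{-1}(x-I)$ modulo $h^2S^{-2}$. By the definition of $\Op$, a symbol in $S^{-2}$ gives an operator of trace norm $\bO(R)$. By Lemma~\ref{lem:szego}(b), $[\bPi,X]$ has bounded trace norm. Therefore
\[
\frac d{d\theta}\log\det T(X_\theta)=\Tr T\bigl(X_\theta^{-1}(X-I)\bigr)+\bO(1)=\mathcal V[\partial_\theta\log\det x_\theta]+\bO(1),
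\]
by Lemma~\ref{lem:szego}(c). Also, $T(X)T(X^{-1})-\bPi$ has bounded trace norm, and both factors are uniformly positive. Thus
\begin{equation}\label{eq:TXinv}
-\log\det T(X^{-1})=\log\det T(X)+\bO(1)=\mathcal V[\log\det x]+\bO(1).
\end{equation}

By \eqref{eq:split}, \eqref{eq:Wsplit} and \eqref{eq:TXinv}, it remains to compare $\sD(X)$ with $\sD(x_\infty)$. We have
\[
\cJ=\sH_n+\Psi\sH_n^*f(\sH_n\sH_n^*)\sH_n,\qquad f(\lambda)=\bigl((1+\lambda)^{-1/2}-1\bigr)/\lambda,
\]
and $f$ is bounded. Hence $\|\cJ\|_{H^{-\ell}\to H^\ell}\le C_\ell n^{C}$ with an exponent independent of $\ell$. Since $\|\cJ\|\le2$, interpolation shows that each of these norms is $\bO(n^\varepsilon)$ for every $\varepsilon>0$.

By Lemma~\ref{lem:szego}(b), $X-x_\infty$ and $X^{-1}-x_\infty^{-1}$ are $\bO(1/n)$ as maps $H^{\ell'}\to H^\ell$, and their commutators with $\bPi$ are $\bO(1/n)$ in trace norm. Replace first $X$ and then $X^{-1}$ by its limit in \eqref{eq:Dm1}. In every difference, the small factor is either such a commutator or is adjacent to a smoothing operator with norms $\bO(n^\varepsilon)$. So $\sD(X)-\sD(x_\infty)$ tends to zero in trace norm. As $\sD(x_\infty)^{-1}$ is uniformly bounded, $\det\sD(X)/\det\sD(x_\infty)\to1$.
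\end{proof}

\subsection{Proof of Theorem~\ref{thm:ratio}}

\begin{lemma}\label{lem:TY}
The norm of $T(Y)^{-1}$ is bounded by a power of $R$, and
\[
\log|\det T(Y)|=\mathcal V[\log\det Z_0]+\Bigl(mq(m-q)+\frac{q^3}3+\frac q6\Bigr)\log R+\cW_n+\bO(1).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the Cauchy data.} Since $A^qF_0=0$ in $\C$ and $[A,R\bar z]=1$, we can write $F_0=\sum_{j<q}(R\bar z)^jv_j/\sqrt{(m+j)!}$ with $Av_j=0$ in $\C$. Then $\Phi=V_R(\bar N^jv_j)_j$ on $\Gamma$, so $E\varphi$ lies in the graph of $\sH_R$. By density, $(\bPi^\perp-\sH_R)E\bPi=0$. The symbol of $E-\widetilde E$ vanishes for $\xi\ge1$, so Lemma~\ref{lem:szego}(a) gives
\begin{equation}\label{eq:EPi}
\widetilde E\bPi\equiv(\bPi+\sH_R)T(\widetilde E).
\end{equation}
The operator $T(\widetilde E)-\bPi$ is tempered and nilpotent. Thus $\det T(\widetilde E)=1$.

\emph{Step 2: the weights.} Put $\chi_R(\xi)=\chi(\xi/(c_\nu R)-1)$ and
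\[
[\xi]_R:=\chi_R(\xi)\Bigl(\chi(\xi)+(1-\chi(\xi))\sqrt{1+\xi^2}\Bigr)+(1-\chi_R(\xi))R,\qquad W(\xi):=\diag\bigl([\xi]_R^{r_j}\bigr).
\]
Then $W=I$ for $\xi\le0$, and $W=W_\infty:=\diag(R^{r_j})$ for $\xi\ge2c_\nu R$. We have $W_\infty V_RW_\infty^{-1}=V_n$, because $r_j-r_{j+1}=1$. Lemma~\ref{lem:szego}(a), applied to $W-W_\infty$, therefore gives
\begin{equation}\label{eq:WPi}
W(P)(\bPi+\sH_R)\equiv\Psi\,T(W).
\end{equation}
Likewise $W(P)^\theta$ commutes with $\bPi$ modulo negligible operators for $0\le\theta\le1$. Differentiating in $\theta$, we get $\log\det T(W)=\Tr T(\log W)+o(1)$. Since $\int_\Gamma\kappa\,ds=2\pi$, Lemma~\ref{lem:szego}(c) with $r=1$ gives
\begin{equation}\label{eq:detW}
2\log\det T(W)=\mathcal V[\log\det W^2]+\sum_{j<q}(2j+1)r_j\log R+o(1).
\end{equation}
The sum over $j$ equals $mq^2-q(4q^2-1)/6$.

\emph{Step 3: the elliptic factor.} Let $\widetilde\chi_R(\xi)=\chi(\xi/(C_\nu R)-1)$ and
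\[
x:=\widetilde\chi_R\,W^{-1}\Bigl(Z_0+\frac{h\kappa}2(Z_1+Z_1^*)\Bigr)W^{-1}+(1-\widetilde\chi_R)I,\qquad X=\Op(x).
\]
On the support of $\widetilde\chi_R$ we have $[\xi]_R\asymp\max(1,\xi)$, with the corresponding symbol estimates. By Lemma~\ref{lem:Z}, $x$ satisfies the hypotheses of Lemma~\ref{lem:edge} for large $n$. The matrix $Z_1-Z_1^*$ decreases rapidly at both ends, and $W,Z_0$ do not depend on $s$. Hence
\[
W(P)^{-1}ZW(P)^{-1}\equiv X+X'+X'',
\]
where $X'$ has a symbol in $hS^{-2}$ and the symbol of $X''$ vanishes for $\xi\le C_\nu R$. By Lemma~\ref{lem:szego}(a), $X''\Psi\equiv0$. Together with \eqref{eq:EPi} and \eqref{eq:WPi}, this gives
\[
T(Y)\equiv T(\widetilde E)^*\,T(W)\,\bigl(\Psi^*(X+X')\Psi\bigr)\,T(W)\,T(\widetilde E).
\]
Each of the five factors is a trace class perturbation of $\bPi$, and has an inverse bounded by a power of $R$. This proves the first assertion. It also shows that the negligible error changes the determinant by a factor $1+\bO(h^\infty)$.

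The operator $X'$ has norm $\bO(h)$ and trace norm $\bO(1)$, while $\Psi(\Psi^*X\Psi)^{-1/2}$ is uniformly bounded. So removing $X'$ changes $\log|\det|$ by $\bO(1)$. We now apply \eqref{eq:detW} and Lemma~\ref{lem:edge}. For $\xi<R\nu$,
\[
\log\det(WxW)=\log\det Z_0+h\kappa\re\tr(Z_0^{-1}Z_1)+\bO\bigl(h^2(1+|\xi|)^{-2}\bigr).
\]
By \eqref{eq:Z1}, the middle term contributes $q(m-q)^2\log R+\bO(1)$ to $\mathcal V$. Finally,
\[
q(m-q)^2+mq^2-\frac{q(4q^2-1)}6=mq(m-q)+\frac{q^3}3+\frac q6 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ratio}]
The determinant $\det(I+\mathbf KB)$ is positive by \eqref{eq:factor}. By \eqref{eq:KBY} and the bound on $T(Y)^{-1}$,
\[
\log\det(I+\mathbf KB)=\log|\det T(Y)|-q\log\det T(a)+o(1).
\]
For $(m,q)=(0,1)$ we have $B=0$ and $Y=a$, and $\cW_n$ is constant. So Lemma~\ref{lem:TY} applies to both terms. With \eqref{eq:detZ} it gives
\[
\log\det(I+\mathbf KB)=\mathcal V\Bigl[\log\frac{\cG_{m,q}}{\cG_{0,1}^q}\Bigr]+\Bigl(mq(m-q)+\frac{q^3-q}3\Bigr)\log R+\cW_n+\bO(1).
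\]
The logarithmic term equals $(C_5-q/3)\log n$. By Lemma~\ref{lem:G}, as $\Xi\to+\infty$,
\[
\int_{-\infty}^\Xi\log\frac{\cG_{m,q}}{\cG_{0,1}^q}\,d\xi=(\varrho+q)(\Xi\log\Xi-\Xi)+\Xi\log\frac{c_{m,q}}{c_{0,1}^q}+\mathcal I_{m,q}-q\mathcal I_{0,1}+\bO(1/\Xi).
\]
Put $\Xi=R\nu(s)$, multiply by $R/2\pi$, and integrate over $\Gamma$. Since $\int_\Gamma\nu\,ds=2|U|$, this gives the terms of orders $n\log n$, $n$ and $\sqrt n$ in $\cA_{m,q}-q\cA_{0,1}$, with an error $\bO(1)$. The terms of order $n^2$ cancel in that difference. This proves Theorem~\ref{thm:ratio}, and hence Theorem~\ref{thm:main}.
\end{proof}

\section{Proofs of the Szeg\H{o}--Widom asymptotics}\label{sec:widom}

If $q=1$, then $\sigma_n=\nu^{2m-1}$ does not depend on $n$. Let $q\ge2$ from now on.

\subsection{Reduction to a scalar Hankel operator}

Let $\mathfrak p$ be the $q$-dimensional irreducible representation of $SL_2(\C)$, written in a weight basis in which it is unitary on $SU(2)$. Let $e=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$. Conjugate by $\diag(N^j)$ and make a constant diagonal change of basis. We may then assume that
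\[
\bPi=\Pi,\qquad \sS=d\mathfrak p(e),\qquad V_n=\exp(n\bar z\sS),\qquad\sigma_n=V_n^*x_\infty V_n,
\]
with a smooth positive matrix function $x_\infty$ independent of $n$. Define $\sH_n$, $\Psi$, $\cJ$ and $\sD$ in this basis as in Section~\ref{sec:edge}. The derivation of \eqref{eq:Dm1} and \eqref{eq:Wsplit} is unchanged.

Write $s_j(\cdot)$ for singular values. The trace norm of $\cJ$ is at most $2\sum_j\min(1,s_j(\sH_n))$. The operator $\sD(x_\infty)$ is a product of two positive operators that are uniformly bounded above and below. So \eqref{eq:Dm1} and \eqref{eq:Wsplit} give
\begin{equation}\label{eq:Wbound}
\bigl|\cW_n-\log\det(I+\sH_n^*\sH_n)\bigr|\le C+C\sum_j\min\bigl(1,s_j(\sH_n)\bigr).
\end{equation}

The next lemma is an instance of the known dependence of loop group determinants on the representation through its Dynkin index; see \cite{PS86,CW15}. We include a direct proof.

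\begin{lemma}\label{lem:dynkin}
Let $H=\Pi^\perp\bar z\,\Pi$. Then
\[
\log\det(I+\sH_n^*\sH_n)=\frac{q^3-q}6\,\log\det(1+n^2H^*H).
\]
\end{lemma}

\begin{proof}
Call the left side $f_q(n)$ and let $n$ be real. For $q=2$, the only nonzero block of $\sH_n$ is $nH$, so the claim holds. In general, let $\mathsf Q=V_n\Pi V_n^{-1}=\Psi\Pi$, and let $\mathsf P=\Psi(\Psi^*\Psi)^{-1}\Psi^*$ be the orthogonal projection onto the same range. Then $\mathsf{PQ}=\mathsf Q$, $\mathsf{QP}=\mathsf P$ and $\partial_n\mathsf Q=[\bar z\sS,\mathsf Q]$. Both $\partial_n\mathsf Q$ and $\mathsf P-\mathsf Q$ are of trace class. Since $(\Psi^*\Psi)^{-1}\Psi^*=\Pi\mathsf P$,
\[
f_q'(n)=2\re\Tr\bigl(\mathsf P[\bar z\sS,\mathsf Q]\mathsf P\bigr)=2\re\Tr\bigl((\mathsf P-\mathsf Q)\bar z\sS\bigr)=2\re\Tr\bigl((\mathsf P-\Pi)\bar z\sS\bigr).
\]
The last step holds because $(\mathsf Q-\Pi)\bar z\sS$ is strictly upper triangular.

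A smooth positive matrix function on $\Gamma$ can be written as $\mathsf g^*\mathsf g$, with $\mathsf g^{\pm1}$ holomorphic in $U$ and smooth up to $\Gamma$ \cite{CG81}. Apply this to $\exp(n\bar ze)^*\exp(n\bar ze)$. Then $\det\mathsf g$ has modulus one on $\Gamma$ and no zeros in $U$. It is therefore constant, and we normalize it to be $1$. Thus $\exp(n\bar ze)=\mathsf u\mathsf g$ with a smooth $\mathsf u:\Gamma\to SU(2)$. It follows that $V_n=\mathfrak p(\mathsf u)\mathfrak p(\mathsf g)$ and $\mathsf P=\mathfrak p(\mathsf u)\Pi\,\mathfrak p(\mathsf u)^{-1}$. By \eqref{eq:comm},
\[
f_q'(n)=\re\frac i\pi\int_\Gamma\bar z\,\tr\bigl(d\mathfrak p(\mathsf u'\mathsf u^{-1})\,d\mathfrak p(e)\bigr)\,ds .
\]
The trace form of $d\mathfrak p$ is a multiple of the trace form of $\mathfrak{sl}_2$. Evaluation at $\diag(1,-1)$ shows that the factor is $\frac12\sum_{j<q}(q-1-2j)^2=(q^3-q)/6$. Hence $f_q'=\frac16(q^3-q)f_2'$, and both functions vanish at $n=0$.
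\end{proof}

\subsection{Proof of Theorem~\ref{thm:W}}

The conformal map identifies $\Pi^\perp\bar z^i\Pi$ with the Hankel matrix formed by the conjugated Taylor coefficients of $\psi^i$ of positive index. Recall that $\sH_n=\Pi^\perp V_n\Pi\cdot T(V_n^{-1})$.

\medskip\noindent\emph{Proof of (i).} The Taylor coefficients of $\psi^i$ decrease rapidly. Truncating them gives $s_j(\sH_n)\le C_\ell n^{2q}j^{-\ell}$ for every $\ell$. By \eqref{eq:Wbound}, $\cW_n=\bO(n^\varepsilon)$. Since $T(\sigma_n)\ge T(\sigma_n^{-1})^{-1}$, all eigenvalues $\lambda_1\ge\lambda_2\ge\cdots$ of the operator in \eqref{eq:W} are at least $1$. So $\cW_n\ge0$.

\medskip\noindent\emph{Proof of (ii).} By Kronecker's theorem \cite[Chapter~1]{P03}, $H$ has finite rank $d$ if and only if $\psi$ is rational of degree $d$. In that case the powers of $\psi$ are rational, so the rank of $\sH_n$ is bounded in $n$. The right side of \eqref{eq:Wbound} is then bounded. Lemma~\ref{lem:dynkin} and $\log\det(1+n^2H^*H)=2d\log n+\bO(1)$ give the claim.

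\medskip\noindent\emph{Proof of (iii).} The $\lambda_j$ are the eigenvalues of $T(x_\infty^{-1})^{1/2}\Psi^*x_\infty\Psi\,T(x_\infty^{-1})^{1/2}$. The $(0,1)$ block of $\sH_n$ is $n\sS_{01}H$, with $\sS_{01}\neq0$. The min-max principle therefore gives
\[
\lambda_j\ge c\,s_j(\sH_n)^2\ge c'n^2s_j(H)^2 .
\]
If $\psi$ is not rational, every $s_j(H)$ is positive. Since all $\lambda_j\ge1$, we get $\liminf\cW_n/\log n\ge2\ell$ for every $\ell$.

\medskip\noindent\emph{Proof of (iv).} A translation or rotation of $U$ does not change the singular values of $H$. So, to estimate them, we take the ellipse with foci $\pm c$, $c^2=\alpha^2-\beta^2$. The range of $\Pi^\perp$ consists of the functions $\overline{Nf_2}$ with $f_2$ in the Hardy space. Hence the $s_j(H)$ are the singular values of the bilinear form
\[
\oint_\Gamma\bar zf_1f_2\,dz=\frac{4i\alpha\beta}{c^2}\int_{-c}^cf_1f_2\sqrt{c^2-x^2}\,dx
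\]
on the Hardy space. The equality follows from $c^2\bar z=(\alpha^2+\beta^2)z-2\alpha\beta\sqrt{z^2-c^2}$ on $\Gamma$. The map $f\mapsto\overline{f(\bar z)}$ is antiunitary on the Hardy space. So, up to a constant factor, the $s_j(H)$ are the eigenvalues of the positive form $\int_{-c}^c|f|^2\sqrt{c^2-x^2}\,dx$.

Expand $f=\sum_j\widehat f_j\,\mathsf U_j(z/c)$ in Chebyshev polynomials of the second kind. The form is a constant multiple of $\sum_j|\widehat f_j|^2$. The curve $\Gamma$ is given by $z=\frac c2(\zeta+\zeta^{-1})$ with $|\zeta|^2=\mu:=(\alpha+\beta)/(\alpha-\beta)$, and $(\zeta-\zeta^{-1})\mathsf U_j=\zeta^{j+1}-\zeta^{-j-1}$. Hence $\|f\|^2\asymp\sum_j\mu^j|\widehat f_j|^2$, and the min-max principle gives $s_j(H)\asymp\mu^{-j}$. Therefore
\[
\log\det(1+n^2H^*H)=2\sum_{j\ge0}\max(\log n-j\log\mu,0)+\bO(\log n)=\frac{(\log n)^2}{\log\mu}+\bO(\log n).
\]
Finally, $\psi$ extends analytically across the unit circle, so $s_j(\sH_n)\le Cn^{2q}e^{-c'j}$. The right side of \eqref{eq:Wbound} is thus $\bO(\log n)$, and Lemma~\ref{lem:dynkin} completes the proof. \qed

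\end{document}
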